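\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\om}{\omega}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

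\title[Weak SYZ fibrations via broken toric models]{Weak SYZ fibrations on Calabi--Yau manifolds via broken toric models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study maximal degenerations of projective Calabi--Yau manifolds of any dimension. We prove that after a base change every such degeneration has a log canonical minimal model whose central fiber is a union of toric varieties. We deduce that the smooth fiber, with any K\"ahler form in a relatively ample real class, has a weak SYZ fibration over the intersection complex of this model. The discriminant has codimension two, the regular fibers are Maslov zero Lagrangian tori filling a set of full measure, and every fiber has arbitrarily small Stein neighborhoods. For projective families this solves a problem of Chakravarthy and Groman. For a simply connected threefold every K\"ahler form is allowed, the base is $S^3$, and the discriminant lies in a finite graph.
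\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the main result}
A \emph{Calabi--Yau manifold} is here a connected complex projective manifold with trivial canonical bundle. Let $C$ be a smooth algebraic curve, let $0\in C$, and let
$$\pi:X\to C^\circ=C\setminus\{0\}$$
be a smooth projective family of Calabi--Yau manifolds of dimension $n$. A \emph{model} of $X$ is a normal variety $\cX$, projective over $C$, which restricts to $X$ over $C^\circ$. It is \emph{minimal} if $(\cX,\cX_{0,\red})$ is log canonical (lc) and $K_{\cX}+\cX_{0,\red}\sim_\Q0$ near the central fiber $\cX_0$. The \emph{essential skeleton} $\Sk(X)$ is the dual complex of the central fiber of a divisorially log terminal (dlt) minimal model \cite{KS,NX}.

\begin{defn}
The degeneration $X$ is \emph{maximal} if $\dim\Sk(X)=n$. A class $\alpha\in H^2(X;\R)$ is \emph{ample} if it is a positive real combination of first Chern classes of $\pi$-ample line bundles.
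\end{defn}

Maximality holds whenever the monodromy on $H^n$ has a Jordan block of size $n+1$ \cite{NX}. Chakravarthy and Groman \cite[Problem 1]{CG} ask for a \emph{weak SYZ fibration} on the fibers of a maximal degeneration, with base dual to the essential skeleton. They construct one for K3 surfaces with a symplectic Kulikov model. We use the following precise form of their notion.

\begin{defn}\label{dfWeak}
Let $(V,\om)$ be a K\"ahler Calabi--Yau manifold of dimension $n$. Let $B\subset\R^N$ be a finite complex of convex polytopes of pure dimension $n$, and let $\Delta$ be the union of its cells of dimension at most $n-2$. A continuous surjection $f:V\to B$ is a \emph{weak SYZ fibration} if
\begin{itemize}
\item $f$ is involutive in the sense of \cite{CV}: it is a uniform limit of smooth maps $f_k:V\to\R^N$ such that the Poisson brackets of the components of $f_k$ tend uniformly to zero;
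\item $B\setminus\Delta$ is a smooth manifold, over which $f$ is a smooth fiber bundle whose fibers are Lagrangian tori of Maslov class zero.
\end{itemize}
\end{defn}

Our main result is that such fibrations exist in every dimension, with no assumption on the degeneration beyond maximality.

\begin{thm}\label{thmMain}
Let $V$ be a fiber of a maximal degeneration $X$, and let $\om$ be a K\"ahler form on $V$ whose class is the restriction of an ample class. Then $(V,\om)$ admits a weak SYZ fibration $f:V\to B$, where $B$ is the intersection complex of a minimal model of a finite base change of $X$. Moreover:
\begin{enumerate}
\item $f^{-1}(\Delta)$ has measure zero, and every fiber of $f$ is connected.
\item Every fiber has a neighborhood basis of Stein domains. By this we mean compact regular sublevel sets $\{\psi\le c\}$ on which $\om=dd^c\psi$ for some integrable complex structure compatible with $\om$.
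\item $B$ is a closed orientable pseudomanifold with Betti numbers $b_i(B)=h^{0,i}(V)$.
\end{enumerate}
\end{thm}

The form $\om$ may be taken Ricci-flat. Properties (1) and (2) exclude maps obtained by fibering part of $V$ and crushing the rest. Property (2) is a convexity condition at the singular fibers, of the kind called for in \cite[\S1.3]{CG}.

\begin{cor}\label{corMain}
Let $V$ be a fiber of a maximal degeneration. If $h^{2,0}(V)=0$, the conclusion of Theorem \ref{thmMain} holds for every K\"ahler form on $V$. If $V$ is a simply connected threefold, then $B$ is homeomorphic to $S^3$. So every K\"ahler form on such a threefold admits a fibration over $S^3$ which is a smooth Lagrangian torus bundle outside a finite graph.
\end{cor}

\subsection{Broken toric models}
Theorem \ref{thmMain} is deduced from a result in algebraic geometry.

\begin{thm}\label{thmToric}
Let $X$ be a maximal degeneration and $\alpha$ an ample class. After a finite base change, $X$ has a minimal model $\cX$ to which $\alpha$ extends as a relatively ample class, and whose central fiber $X_0$ is reduced and has the following properties.
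\begin{enumerate}
\item An algebraic torus acts on $X_0$ with finitely many orbits. The moment polytopes of the orbit closures with respect to $\alpha$ have pairwise disjoint relative interiors, and form a polytopal complex $B$.
\item Every orbit of dimension $n-1$ lies on exactly two components of $X_0$. Along it, $\cX$ is locally isomorphic to $(\C^*)^{n-1}\times\{xy=t^e\}$ for some $e\geq1$, where $t$ is a coordinate on the base.
\end{enumerate}
\end{thm}

We call $\cX$ a \emph{broken toric model}, $B$ its \emph{intersection complex}, and the orbits in (2) its \emph{walls}. The components of $X_0$ are toric varieties, which we do not require to be normal. Such unions are the subject of \cite{Al}.

\begin{rmk}
By adjunction the lc centers of $(\cX,X_0)$ are the orbit closures. Sorting the valuations in $\Sk(X)$ by their centers therefore partitions $\Sk(X)$ into pieces indexed by the cells of $B$. An $n$-cell corresponds to a point, and a wall to an open segment joining two such points. This is the sense in which $B$ is dual to $\Sk(X)$. For a Kulikov model the same recipe gives the duality used in \cite{CG}.
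\end{rmk}

\begin{rmk}
A broken toric model need not be a toric degeneration in the sense of Gross and Siebert \cite{GS}. Their total space is toric near the points of the deepest stratum, and may fail to be so along hypersurfaces in the walls. Ours is toric along the whole of each wall, and all the failure is confined to the smaller orbits. In this it resembles the mirror families of \cite{GHK}.

The quintics $x_0\cdots x_4+\sum_j t^{c_j}x_j^5=0$ show the difference. If all $c_j=1$, the total space is singular along a quintic curve in each wall, and the moment images of these curves have codimension one. If the $c_j>0$ are distinct, a single monomial dominates on each wall, and the curves have moved into the boundaries of the walls.
\end{rmk}

\subsection{The general context}
The conjecture of Strominger, Yau and Zaslow \cite{SYZ} predicts special Lagrangian torus fibrations near a maximal degeneration. Its symplectic part asks for a Lagrangian fibration of the whole manifold with discriminant of codimension two. Earlier results of which we are aware are of two kinds.

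Those of the first kind are global, and concern particular classes of manifolds. Ruan \cite{Ru} treats hypersurfaces in toric varieties by flowing to the toric boundary. Casta\~no-Bernard and Matessi \cite{CM} build fibered symplectic six-manifolds from affine manifolds with singularities. Evans and Mauri \cite{EM} construct a local model for the negative vertex whose discriminant has codimension two. Chakravarthy and Groman \cite{CG} treat K3 surfaces. There they obtain more than we do, since their singular fibers are nodal, but their proof uses classification theorems special to real dimension four.

Those of the second kind apply to all maximal degenerations, and fiber only a part of the manifold. Fern\'andez de Bobadilla and Pe\l ka \cite{FP} fiber a region with boundary by Maslov zero Lagrangian tori. Li \cite{Li}, using the valuatively independent bases of Blum and Liu \cite{BL}, constructs special Lagrangian fibrations on open sets whose share of the volume tends to one. Neither result describes the complement of the fibered region. In non-Archimedean geometry a general fibration with discriminant of codimension two is due to Nicaise, Xu and Yu \cite{NXY}. Theorem \ref{thmMain} is a symplectic counterpart of their theorem.

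\subsection{Outline of the proof of Theorem \ref{thmMain}}
The components of a dlt minimal model can be complicated varieties, and we make no attempt to fiber them. We change the model instead. There are three steps.
\begin{itemize}
\item In the \emph{preparatory step} we attach to a finite set $J$ of rational points of $\Sk(X)$ a degeneration of $X$ over a base of dimension $|J|$. A torus acts on its central fiber $X_J$. These families were introduced by Blum and Liu \cite{BL}, following constructions in K-stability.
\item In the \emph{hard step} we show that $X_J$ has finitely many orbits for a suitable $J$. This is the main new point. If a component of $X_J$ has a quotient of dimension $d>0$, we add finitely many points to $J$ so that all components lying over it have quotients of smaller dimension. The difficulty is that the quotients are not normal. We handle it with Koll\'ar's theory of sources of lc centers \cite{K1}.
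\item Finally we restrict the family to a generic monomial curve. The smooth fibers are then asymptotically invariant under the torus, and this forces the normal form along the walls. The map $f$ is the moment map composed with parallel transport to $X_0$. This last construction is Ruan's \cite{Ru}. As in \cite{HK}, convergence of the transport comes from a \L ojasiewicz inequality. As in \cite{Ru,CG}, smoothness comes from conservation of a local moment map.
\end{itemize}

\subsection{Prospects}
Several questions remain open. We do not show that the singular fibers are finite unions of isotropic submanifolds, or that $f$ can be made smooth along them. We do not show in general that $B$ is homeomorphic to $\Sk(X)$. Our tori are not claimed to be special. The problem in \cite{CG} also allows non-projective families and taming forms, and the minimal model program used here does not reach these.

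\section{The preparatory step}

By Moser's argument, the symplectic manifold $(V,\om)$, together with the homotopy class of the trivialization of its canonical bundle, depends only on the ample class $\alpha$, and not on the fiber or on the K\"ahler form. We may therefore shrink $C$ and make finite base changes.

\subsection{Minimal models}
We take $C$ affine, with an \'etale function $t:C\to\mathbb A^1$ vanishing only at $0$. Let $\Omega$ be a nowhere vanishing relative $n$-form on $X$. After semistable reduction and multiplication of $\Omega$ by a power of $t$, the form
$$\Theta=\Omega\wedge dt/t$$
has at most a simple pole along every prime divisor on every model, and has a pole along some component of multiplicity one of some central fiber.

If $\Theta$ has a pole along $E$, we call the valuation $\ord_E$ of $\C(X)$ \emph{essential}. Up to scale these are the rational points of $\Sk(X)$. We fix an essential valuation $v_1$ with $v_1(t)=1$. A model is minimal exactly when all components of its central fiber are essential, and its lc places are then the essential valuations. Minimal models exist \cite{NX}. Each is dominated by a $\Q$-factorial dlt minimal model on which any given finite set of essential valuations appear as divisors \cite[\S1.4]{K2}.

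Let $\cY$ be a dlt minimal model. Its \emph{strata} are the irreducible components of the intersections of components of $\cY_0$. A stratum $S$ is normal and carries an iterated residue $\Theta_S$ of $\Theta$. The divisor $D_S=-\dv\Theta_S$ is reduced, and $(S,D_S)$ is dlt \cite[\S4.2]{K2}. By a \emph{place} of $S$ we mean a positive rational multiple of $\ord_E$, where $E$ is a divisor over $S$ along which $\Theta_S$ has a pole. The places are the monomial valuations, with positive rational weights, in the local equations of $D_S$ at the generic points of the smaller strata.

We will use the following known facts.

\begin{thm}\label{thmSources}
Let $\cY\to\cX$ be a morphism of minimal models of a maximal degeneration, with $\cY$ dlt. Let $S$ be a stratum of $\cY$, let $Z\subset\cX$ be its image, and let $S\to\tilde Z\to Z$ be the Stein factorization.
\begin{enumerate}
\item $S$ contains a stratum of dimension zero \cite[Theorem 10]{K1}.
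\item $Z$ is normal outside the lc centers strictly contained in it \cite[Theorem 9.1]{Fu}.
\item If $Z'\subset Z$ is an lc center, every irreducible component of its preimage in $\tilde Z$ is the image of a stratum contained in $S$ \cite[Corollary 11]{K1}.
\item If $S$ is minimal among the strata with image $Z$, then $\C(\tilde Z)/\C(Z)$ is Galois, and each element of the Galois group is induced by a crepant birational self-map of $(S,D_S)$ \cite[Proposition 19]{K1}.
\end{enumerate}
\end{thm}

A stratum as in (4) is called a \emph{source} of $Z$.

\subsection{Degenerations with a torus action}
Write $\alpha=\sum_{i=1}^\rho\alpha_ic_1(L_i)$, where the $L_i$ are $\pi$-ample and the $\alpha_i>0$ are linearly independent over $\Q$. For a rational class, $\rho=1$. For $m\in\N^\rho$ put $L_m=\bigotimes L_i^{m_i}$. We \emph{narrow} the $L_i$ when we replace them by $L_{m_1},\dots,L_{m_\rho}$, where the $m_i$ span a cone with $(\alpha_1,\dots,\alpha_\rho)$ in its interior. Using fixed rational sections of the $L_i$, we regard $R_m=H^0(X,L_m)$ as a subspace of $\C(X)$.

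Let $J=\{v_1,\dots,v_r\}$ be a finite set of essential valuations containing $v_1$. Put
$$A_J=\Big\{(c,u)\in C\times\mathbb A^r\ \Big|\ t(c)=\prod_ju_j^{v_j(t)}\Big\}.$$
This variety is smooth, with \'etale coordinates $u_1,\dots,u_r$. The torus $T=(\C^*)^{r-1}$ scales $u_2,\dots,u_r$, and acts on $u_1$ so that $t$ is invariant. Over $C^\circ$ we have $A_J=C^\circ\times T$.

A \emph{weight} is a pair $\chi=(m,a)$ with $m\in\N^\rho$, $a\in\Z^r$ and $a_1=0$. Define
$$\cR_\chi=\{s\in R_m\mid v_j(s)\ge a_j\text{ for all }j\},\qquad \cR=\bigoplus_{\chi=(m,a)}\cR_\chi\,u^{-a}.$$
We write $\cR^J$ when $J$ varies. Extend $v_j$ to the Gauss valuation $\tilde v_j$ of $\C(X)(u_2,\dots,u_r)$ given by $\tilde v_j(su^{-a})=v_j(s)-a_j$. Then $\tilde v_j(u_i)=\delta_{ij}$ for all $i$ and $j$. The ring $\cR$ is cut out of $\bigoplus_mR_m[u_2^{\pm1},\dots,u_r^{\pm1}]$ by the conditions $\tilde v_j\ge0$. It is therefore a normal domain, and $u_j\cR=\{\tilde v_j>0\}$ is prime. Its part of degree $m=0$ is $\cO(A_J)$.

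The next proposition is a version of the construction in \cite{BL}. We include a proof since we allow several line bundles and arbitrary multiplicities $v_j(t)$.

\begin{prop}\label{propFamily}
The ring $\cR$ is finitely generated. After narrowing the $L_i$ there is a normal $T$-variety $\cX_J$, projective over $A_J$ and equal to $X\times T$ over $C^\circ$, on which the $L_i$ extend to very ample $T$-linearized bundles $\cL_i$ with $\cR=\bigoplus_mH^0(\cX_J,\cL_m)$. Further narrowing does not change $\cX_J$.

Near the origin of $A_J$ the family is flat, and $\Omega$ generates its relative dualizing sheaf. The fiber $X_J$ over the origin is semi-log canonical and Cohen--Macaulay.
\end{prop}

\begin{proof}
Let $\cY$ be a $\Q$-factorial dlt minimal model with divisors $E_j$ such that $v_j=\ord_{E_j}$. By the Izumi-type estimate \cite[Theorem 6.1]{BFJ} there is an integer $\kappa$ such that
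$$|\ord_E(s)-\ord_E(t)\,v_1(s)|\le\kappa|m|$$
for all components $E$ of $\cY_0$ and all nonzero $s\in R_m$. Dividing a homogeneous element of $\cR$ by a monomial in $u_1,\dots,u_r$, we can make all its valuations $\tilde v_j$ zero. So $\cR$ is generated by the $u_j$ and by the $\cR_{m,a}u^{-a}$ with all $|a_j|\le\kappa|m|$. If $\bar L_m$ is the closure in $\cY$ of the chosen divisor of $L_m$, then
$$\cR_{m,a}=H^0\Big(\cY,\ \bar L_m-\sum_ja_jE_j+\kappa|m|\sum_{E\ne E_1,\dots,E_r}E\Big).$$
These divisors range over a rational polyhedral cone and are big over $C$ for $m\neq0$. For small $\epsilon>0$ the pair $(\cY,\cY_{0,\red}-\epsilon\cY_0)$ is klt with trivial log canonical class. Finite generation now follows from \cite[Corollary 1.1.9]{BCHM}.

The vector $(\alpha_i)$ lies on no rational hyperplane, so it lies in an open GIT chamber for the action of $(\C^*)^\rho$ on $\Spec\cR$. Let $\cX_J$ be the corresponding quotient. Narrow the $L_i$ to sufficiently divisible degrees in this chamber. The divisors $\{u_j=0\}$ of $\cX_J$ are prime, with valuations $\tilde v_j$, and their complement is $X\times T$. This gives the description of the sections of $\cL_m$.

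Consider the form
$$\tilde\Theta=\Theta\wedge\frac{du_2}{u_2}\wedge\dots\wedge\frac{du_r}{u_r}=\Omega\wedge\frac{du_1}{u_1}\wedge\dots\wedge\frac{du_r}{u_r}.$$
On $\cY\times(\bP^1)^{r-1}$ the divisor $-\dv\tilde\Theta$ is a dlt boundary, and each $\tilde v_j$ is one of its lc places. Hence $\tilde\Theta$ has at most a simple pole along every divisor over $\cX_J$, and on $\cX_J$ we have $\dv\tilde\Theta=-\dv(u_1\cdots u_r)$. Thus $(\cX_J,\dv(u_1\cdots u_r))$ is lc. This implies that the family is flat with semi-log canonical fibers near the origin; see \cite[Theorem 4.54 and Corollary 4.56]{K3} and \cite[\S2.1]{BL}. The formula for $\dv\tilde\Theta$ says that $\Omega$ generates the relative dualizing sheaf. Finally $\cX_J$ is smooth outside the Cartier divisor $\dv(u_1\cdots u_r)$. So it is klt, hence Cohen--Macaulay, and $X_J$ is Cohen--Macaulay too.
\end{proof}

Let $Y$ be an irreducible component of $X_J$. Its \emph{complexity} is the transcendence degree of $\C(Y)^T$. We say that $s\in\cR_{m,a}$ \emph{vanishes on $Y$} if the section $su^{-a}$ of $\cL_m$ does. A section which does not vanish on $Y$ is not divisible by any $u_j$, so
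\begin{equation}\label{eqExact}
s\in\cR_{m,a}\text{ does not vanish on }Y\ \Longrightarrow\ v_j(s)=a_j\text{ for all }j.
\end{equation}

Since $X_J$ is reduced, $u_1,\dots,u_r$ is a regular system of parameters at the generic point of $Y$. The order of vanishing at this point is then an lc place of $\tilde\Theta$. On $\cY\times(\bP^1)^{r-1}$ it is a monomial valuation in the boundary divisors. Its restriction to $\C(X)$ is therefore a positive multiple of an essential valuation, which we call $v_Y$. If $s,s'\in\cR_\chi$ and $s'$ does not vanish on $Y$, then
\begin{equation}\label{eqvY}
v_Y(s)\ge v_Y(s'),\quad\text{with strict inequality if and only if $s$ vanishes on $Y$.}
\end{equation}

Next we compare two sets $J\subset J'=\{v_1,\dots,v_{r'}\}$, with the $L_i$ narrowed enough for both. A weight $(m,a')$ for $J'$ gives a weight $(m,a)$ for $J$ by truncation, and $\cR^{J'}_{m,a'}\subset\cR^J_{m,a}$.

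\begin{lemma}\label{lmOver}
Let $\eta$ be the generic point of a component $Y'$ of $X_{J'}$, and put
$$\Lambda=\cO_{\cX_{J'},\eta}/(u_1,\dots,u_r).$$
Then $\Lambda$ is a regular local ring with parameters $u_{r+1},\dots,u_{r'}$. Its fraction field is $\C(Y)(u_{r+1},\dots,u_{r'})$ for a component $Y$ of $X_J$. An element of $\cR^{J'}_{m,a'}$ which does not vanish on $Y'$ does not vanish on $Y$.
\end{lemma}

We say that $Y'$ \emph{lies over} $Y$.

\begin{proof}
The first claim holds because $u_1,\dots,u_{r'}$ is a regular system of parameters at $\eta$. Inverting $u_{r+1},\dots,u_{r'}$ in $\cR^{J'}$ gives $\cR^J[u_{r+1}^{\pm1},\dots,u_{r'}^{\pm1}]$. The corresponding open subset of $\cX_{J'}$ is $\cX_J\times(\C^*)^{r'-r}$, and in it $u_1=\dots=u_r=0$ defines $X_J\times(\C^*)^{r'-r}$. So the generic point of $\Spec\Lambda$ is the generic point of $Y\times(\C^*)^{r'-r}$ for some $Y$. It specializes to $\eta$, which gives the last claim.
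\end{proof}

\subsection{Quotients}
For a weight $\chi$ with $m\ne0$, the variety $\cX^\chi=\Proj\bigoplus_l\cR_{l\chi}$ is a model of $X$. An element on which all the $\tilde v_j$ are positive has a power divisible by $t$. So every component of the central fiber of $\cX^\chi$ is the center of some $v_j$, and by normality its valuation is $v_j$. Thus $\cX^\chi$ is a minimal model.

Let $\Gamma_Y$ be the cone spanned by the weights of the elements which do not vanish on $Y$. Its nonzero elements have $m\ne0$, so it contains no line.

\begin{lemma}\label{lmChains}
Let $Y$ be a component of $X_J$ of complexity $d$. The cone $\Gamma_Y$ is a finite union of simplicial cones, each with generators $\chi_0,\dots,\chi_k$ such that the following hold.
\begin{enumerate}
\item The models $\cX^i=\cX^{\chi_i}$ are related by morphisms $\cX^k\to\dots\to\cX^0$.
\item There are very ample bundles $H_i$ on $\cX^i$ such that $H^0(\cX^k,\bigotimes H_i^{p_i})=\cR_{\sum p_i\chi_i}$ for all sufficiently divisible $p\in\N^{k+1}$.
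\item The center $Z$ of $v_Y$ on $\cX^k$ is an lc center of dimension $d$. A section as in (2) vanishes on $Z$ if and only if it vanishes on $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use variation of GIT quotients for the action of $(\C^*)^\rho\times T$ on $\Spec\cR$; see \cite[\S\S5--6]{AH}. There are finitely many GIT cones. The quotient $\cX^\chi$ depends only on the GIT cone $\lambda$ with $\chi$ in its relative interior, and it maps to the quotients given by the faces of $\lambda$. Each rational $\chi\in\lambda$ gives a $\Q$-line bundle on this quotient, additively in $\chi$. It is the pullback of the ample bundle $\cO(1)$ of $\cX^\chi$.

The cone $\Gamma_Y$ is the orbit cone of a general point over $Y$, so it is a union of GIT cones. Take the barycentric subdivision. Its maximal cones have generators $\chi_i$ in the relative interiors of a flag $\lambda_0\subset\dots\subset\lambda_k$ of GIT cones. Taking the $\chi_i$ sufficiently divisible and using normality of $\cR$ gives (1) and (2).

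The bundles in (2) are globally generated. So the sections not vanishing on $Z$ are those with the least value of $v_Y$. By \eqref{eqvY} these are the sections not vanishing on $Y$. As $\chi_k$ lies in the relative interior of $\Gamma_Y$, it follows that $\C(Z)=\C(Y)^T$.
\end{proof}

\section{The hard step}

In this section we prove the following.

\begin{thm}\label{thmFree}
There is a finite set $J$ of essential valuations such that, for every weight $\chi$, the restrictions to $X_J$ of the elements of $\cR_\chi$ span a space of dimension at most one.
\end{thm}

The proof plays two facts against each other. If the complexity fails to drop when $J$ is enlarged, then many sections of one weight maximize all the new valuations at once. The next proposition shows that, for well chosen valuations, there cannot be so many.

\begin{prop}\label{propHard}
Let $\cX^k\to\dots\to\cX^0$ be morphisms of minimal models of a maximal degeneration. Let $H_i$ be very ample on $\cX^i$, and for $p\in\N^{k+1}$ let $H_p$ be the bundle $\bigotimes H_i^{p_i}$ on $\cX^k$. Let $Z\subset\cX^k$ be an lc center of dimension $d>0$. Then there is a finite set $I$ of essential valuations with the following property.

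For every $p\neq0$ and every sufficiently divisible $l$ there is $s\in H^0(\cX^k,H_{lp})$, not vanishing on $Z$, such that any sections $\theta_0,\dots,\theta_d$ of $H_{lp}$ with
$$v(\theta_i/s)\ge0\quad\text{for all $i$ and all $v\in I$}$$
satisfy a nontrivial homogeneous polynomial relation on $Z$.
\end{prop}

What matters is that one set $I$ works for all $p$, including those near the boundary of the orthant.

\subsection{Proof of Theorem \ref{thmFree}}

\begin{proof}[Proof of Theorem \ref{thmFree} assuming Proposition \ref{propHard}]
Let $d(J)$ be the largest complexity of a component of $X_J$.

\medskip\noindent\textit{Step 1: Lowering the complexity.}
Suppose $d=d(J)>0$. Apply Proposition \ref{propHard} to each chain of Lemma \ref{lmChains}, for each component of complexity $d$. Let $J'$ be the union of $J$ with the resulting sets $I$. We claim that $d(J')<d$.

Suppose a component $Y'$ of $X_{J'}$ has complexity at least $d$. Invariant rational functions are ratios of sections of equal weight. So there are $\theta_0,\dots,\theta_d\in\cR^{J'}_{m,a'}$, for some weight $(m,a')$, which satisfy no homogeneous relation on $Y'$. Let $Y$ and $\Lambda$ be as in Lemma \ref{lmOver}.

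Every nonzero polynomial in the ratios $\theta_i/\theta_0$ is a unit of $\Lambda$. These ratios therefore generate a subfield of $\Lambda$ of transcendence degree $d$, and it is contained in $\C(Y)^T$. Hence $Y$ has complexity exactly $d$, the $\theta_i$ satisfy no homogeneous relation on $Y$, and $\C(Y)^T$ is algebraic over this subfield. Since $\Lambda$ is integrally closed,
\begin{equation}\label{eqUnits}
\text{every nonzero element of $\C(Y)^T$ is a unit of $\Lambda$.}
\end{equation}

The truncated weight $(m,a)$ lies in $\Gamma_Y$, hence in one of the cones of Lemma \ref{lmChains}. Replace the $\theta_i$ by a sufficiently divisible common power, and let $s\in\cR^J_{m,a}$ be the section given by Proposition \ref{propHard}. It does not vanish on $Y$.

The element $su^{-a}\prod_{j>r}u_j^{-v_j(s)}$ lies in $\cR^{J'}$, and $\theta_0u^{-a'}$ does not vanish on $Y'$. Their ratio
$$\frac{s}{\theta_0}\prod_{j>r}u_j^{\,a'_j-v_j(s)}$$
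therefore lies in $\Lambda$. By \eqref{eqUnits} the first factor is a unit. As the $u_j$ with $j>r$ are regular parameters, $v_j(s)\le a'_j$ for $j>r$. For $j\le r$ the same holds by \eqref{eqExact}. Since $v_j(\theta_i)\ge a_j'$, we get $v(\theta_i/s)\ge0$ for all $v\in J'$. By Proposition \ref{propHard} and Lemma \ref{lmChains}(3), the $\theta_i$ satisfy a homogeneous relation on $Y$. This is a contradiction.

Starting from $\{v_1\}$, after at most $n$ such enlargements we reach a set $J$ with $d(J)=0$.

\medskip\noindent\textit{Step 2: Separating the components.}
Let $d(J)=0$, and let $J'$ consist of $J$ and the valuations $v_Y$ for all components $Y$ of $X_J$. Let $\theta_1,\theta_2\in\cR^{J'}_{m,a'}$, and suppose $\theta_1$ does not vanish on some component $Y'$ of $X_{J'}$. Let $Y'$ lie over $Y$. Then $\theta_1$ does not vanish on $Y$. Since $\C(Y)^T=\C$, some combination $\theta=\theta_2-c\theta_1$ with $c\in\C$ vanishes on $Y$.

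Write $v_Y=v_j\in J'$. By \eqref{eqvY} we have $v_j(\theta)>v_j(\theta_1)\ge a_j'$. So $\theta u^{-a'}$ is divisible by $u_j$ and vanishes on all of $X_{J'}$. Thus $J'$ has the required property.
\end{proof}

\subsection{Proof of Proposition \ref{propHard}}
We need the following lemma, whose proof is given in \S\ref{secConj}.

\begin{lemma}\label{lmConj}
In the setting of Theorem \ref{thmSources}, let $w$ be a place of $S$. Every valuation of $\C(\tilde Z)$ which agrees with $w$ on $\C(Z)$ is the restriction of a place of $S$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{propHard} assuming Lemma \ref{lmConj}]
Choose a dlt minimal model $\cY\to\cX^k$ and a source $S\subset\cY$ of $Z$. Let $Z_i\subset\cX^i$ be the image of $Z$, and let $S\to\tilde Z_i\to Z_i$ be the Stein factorization. We will find sections on $S$ which vanish as much as possible at a finite set of places, and then make them descend to the $Z_i$.

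\medskip\noindent\textit{Step 1: The choice of places.}
There is a finite nonempty set $W$ of places of $S$ such that for every $i$:
\begin{enumerate}
\item[(a)] each irreducible component of the preimage in $\tilde Z_i$ of an lc center strictly contained in $Z_i$ is the center of some $w\in W$;
\item[(b)] each valuation of $\C(\tilde Z_i)$ which agrees on $\C(Z_i)$ with a member of $W$ is the restriction of a member of $W$.
\end{enumerate}
Indeed, $S$ has a place by Theorem \ref{thmSources}(1), since $\dim S>0$. This is the only use of maximality. Theorem \ref{thmSources}(3) gives (a). We then arrange (b) for $i=0,1,\dots,k$ in this order, each time adding finitely many places by Lemma \ref{lmConj}. The $i$th addition does not change the set of restrictions of $W$ to $\C(Z_i)$, nor therefore to $\C(Z_j)$ for $j<i$. So it preserves (b) at the earlier indices.

For a nonzero $s\in H^0(S,H_p)$ put
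$$h(s)=\min_{w\in W}w(s)\geq0,$$
where $w(s)$ is computed in a trivialization of $H_p$ at the center of $w$. Then $h(ss')\ge h(s)+h(s')$ and $h(s^l)=l\,h(s)$.

\medskip\noindent\textit{Step 2: Finite generation.}
Let $(S_1,D_1)\to(S,D_S)$ be a $\Q$-factorial dlt modification on which every $w\in W$ has divisorial center. There is an effective $\Q$-divisor $E$ supported on $D_1$ such that $h(s)\ge\lambda$ if and only if $\dv s\ge\lambda E$ on $S_1$.

Let $Q=\Spec_{S_1}\bigoplus_pH_p$, which is the total space of $\bigoplus_iH_i^{-1}$. Let $D_Q$ be the sum of the pullback of $D_1$ and the $k+1$ coordinate hyperplane bundles. Then $(Q,D_Q)$ is $\Q$-factorial and dlt, and $K_Q+D_Q\sim0$. As the $H_i$ are globally generated, $Q$ is projective over $U=\Spec\bigoplus_pH^0(S,H_p)$.

We apply \cite[Theorem 1.1]{Bi}. It states that if $(Q,D'+D'')$ is lc and projective over $U$, with $D',D''$ effective $\Q$-divisors, $D''$ $\Q$-Cartier and $K_Q+D'+D''\sim_{\Q,U}0$, then $(Q,D')$ has a Mori fiber space or a good minimal model over $U$. In both cases the log canonical algebra of $(Q,D')$ over $U$ is finitely generated. Take $D''$ to be the pullback of $\epsilon E$ for a small rational $\epsilon>0$, and $D'=D_Q-D''$. We find that
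$$\bigoplus_{p,\lambda}\{s\in H^0(S,H_p)\mid s=0\text{ or }h(s)\ge\lambda\}$$
is finitely generated, where $\lambda\geq0$ runs over the multiples of a fixed positive integer.

The degrees $(p,\lambda)$ which occur thus span a cone $\{0\le\lambda\le\tau(p)\}$, where $\tau$ is a rational piecewise linear function on $\R_{\ge0}^{k+1}$. Call $s\in H^0(S,H_p)$ \emph{extremal} if $h(s)=\tau(p)$. Every $p$ has a multiple with an extremal section.

\medskip\noindent\textit{Step 3: Descent.}
We show that every $p\ne0$ has a multiple with an extremal section which comes from $\cX^k$. Let $i$ be the largest index with $p_i>0$. Then $H_p$ is pulled back from an ample bundle on $\cX^i$. If $\tau(p)=0$, any section not vanishing on $Z_i$ will do. So let $\tau(p)>0$. After scaling $p$, let $s\in H^0(S,H_p)=H^0(\tilde Z_i,H_p)$ be extremal.

Let $q$ be the degree of $\tilde Z_i\to Z_i$. The norm $Ns$ is a section of $H_{qp}$ on the normalization of $Z_i$. For $w\in W$ we have
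$$w(Ns)=\sum_{w'}q_{w'}\,w'(s),$$
where $w'$ runs over the extensions of $w|_{\C(Z_i)}$ to $\C(\tilde Z_i)$, and the local degrees $q_{w'}$ add up to $q$. By (b) each $w'(s)$ is at least $\tau(p)$. Hence $Ns$ is extremal.

In particular $w(Ns)>0$ for all $w\in W$. By (a) and Theorem \ref{thmSources}(2), $Ns$ vanishes on the preimage of the non-normal locus of $Z_i$. A power of $Ns$ then lies in the conductor, and so is a section on $Z_i$. By Serre vanishing a further power extends to $\cX^i$.

Now subdivide $\R_{\ge0}^{k+1}$ into finitely many rational cones on which $\tau$ is linear. On each ray of the subdivision choose a section on $\cX^k$ which is extremal on $S$. Call these sections $g_1,\dots,g_N$. A product of sections $g_j$ belonging to a single cone is extremal. So for every $p$ and every sufficiently divisible $l$, some monomial $s$ in the $g_j$ is an extremal section of $H_{lp}$. This is the section $s$ of the statement.

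\medskip\noindent\textit{Step 4: The choice of valuations.}
Let $w\in W$. At the generic point of its center, $\cY$ is smooth, with regular parameters $x_1,x_2,\dots,y_1,y_2,\dots$ defining the components of $\cY_0$. Here the $x_i$ cut out $S$, and $w$ is monomial in the $y_i$. Fix an integer $M$ larger than all the $w(g_j|_S)$. Let $v_w$ be the monomial valuation with $v_w(y_i)=w(y_i)$ and $v_w(x_i)=M$. It is a multiple of an essential valuation. Expanding in the parameters, we see that every section $\theta$ of $H_{lp}$ on $\cY$ satisfies
\begin{equation}\label{eqLift}
v_w(\theta)\le w(\theta|_S),\qquad\text{while}\qquad v_w(g_j)=w(g_j|_S)\ \text{ for all }j.
\end{equation}
Let $I$ be the set of essential valuations proportional to the $v_w$.

\medskip\noindent\textit{Step 5: Conclusion.}
Let $s$ be an extremal monomial, and suppose $v(\theta_i/s)\ge0$ for all $v\in I$. By \eqref{eqLift}, on $S$ we have $w(\theta_i/s)\ge0$ for all $w\in W$.

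Since $S$ is a source, the center of $w$ does not dominate $Z$. So $w$ is nontrivial on $\C(Z)$, and the residue field of $w|_{\C(Z)}$ has transcendence degree at most $d-1$. The residues of the $d+1$ functions $\theta_i/s$ therefore satisfy a nonzero homogeneous polynomial $P_w$ with complex coefficients. Let $P=\prod_wP_w$, and let $e$ be its degree. Then
$$w\big(P(\theta_0,\dots,\theta_d)\big)>w(s^e)\qquad\text{for all }w\in W.$$
As $s^e$ is extremal, $P(\theta_0,\dots,\theta_d)$ must vanish identically on $S$, hence on $Z$.
\end{proof}

\subsection{Conjugates of places}\label{secConj}

\begin{proof}[Proof of Lemma \ref{lmConj}]
If $w$ is trivial on $\C(Z)$ there is nothing to prove. Otherwise all the valuations concerned are multiples of divisorial ones.

Let $S'\subset S$ be a source of $Z$. Put $F=\C(\tilde Z)$, and let $F'$ be the algebraic closure of $\C(Z)$ in $\C(S')$. Since $S'$ dominates $\tilde Z$, we have $F\subset F'$. We claim:
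\begin{itemize}
\item[$(*)$] A divisorial valuation of $F'$ is the restriction of a place of $S'$ if and only if its restriction to $F$ is the restriction of a place of $S$.
\end{itemize}
The lemma follows from $(*)$. Indeed, let $w'$ be a valuation of $F$ which agrees with $w$ on $\C(Z)$, and extend $w|_F$ and $w'$ to $F'$. The first extension comes from a place of $S'$, by $(*)$. By Theorem \ref{thmSources}(4) the two extensions are related by a crepant birational self-map of $S'$, so the second also comes from a place of $S'$. Now apply $(*)$ again.

To prove $(*)$, let $P$ be a prime divisor on a smooth variety $U$ with function field $F$. We shrink $U$ freely around the generic point of $P$. Resolve the rational map $S\dashrightarrow U$ to a projective morphism $\varphi:\hat S\to U$, without modifying the generic points of the strata which dominate $Z$. Its fibers are connected. Put $\hat D=-\dv\Theta_S$ on $\hat S$. We may assume that $\hat S$ is smooth, and that the union $G$ of the support of $\hat D$, the exceptional divisors and $\varphi^{-1}(P)$ is a simple normal crossings divisor, all of whose vertical strata dominate $P$.

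Let $\delta\ge0$ be the largest number for which $\hat D+\delta\varphi^*P$ has coefficients at most one. Then $\ord_P$ is the restriction of a place of $S$ if and only if $\delta=0$. We have
$$K_{\hat S}+G\sim_{\Q,U}E:=G-\hat D-\delta\varphi^*P\ge0.$$
The support of $E$ omits some component of $\varphi^{-1}(P)$, and it omits the generic point of $S'$.

Over the generic point of $U$ the divisor $E$ is exceptional over $S$. So there $(\hat S,G)$ has a good minimal model, of Kodaira dimension zero. For small $\epsilon>0$ all lc centers of $(\hat S,G-\epsilon\varphi^*P)$ dominate $U$. A dlt pair with these two properties has a good minimal model over $U$, which is reached by a minimal model program with scaling \cite[Theorem 1.1 and Corollary 2.9]{HX}. This program is also one for $K_{\hat S}+G$, and it is an isomorphism outside the support of $E$. Let $(S^+,G^+)$ be the resulting dlt pair, and keep the name $\varphi$ for its map to $U$.

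The transform of $E$ is semiample over $U$ and has Kodaira dimension zero on the generic fiber, so it is vertical. Being nef, it is a multiple of $\varphi^*P$. As it omits a component of this fiber, it is zero. Thus
$$G^+=-\dv\Theta_S+\delta\varphi^*P,$$
and $G^+$ contains every component of $\varphi^{-1}(P)$ with coefficient one.

The transform $S'^+$ of $S'$ is a stratum of $(S^+,G^+)$, or $S^+$ itself. By adjunction, $-\dv\Theta_{S'}+\delta\varphi^*P$ is a dlt boundary on $S'^+$. It has coefficient one along every component of the fiber over $P$, since each such component is a stratum. If $\delta>0$, it follows that no place of $S'$ restricts to $\ord_P$. If $\delta=0$, every component of that fiber is a place of $S'$. By Stein factorization, every extension of $\ord_P$ to $F'$ is, up to scale, the restriction of one of these components. This proves $(*)$.
\end{proof}

\section{Weak SYZ fibrations from broken toric models}

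In this section we prove Theorem \ref{thmToric} and then Theorem \ref{thmMain}. Fix $J$ as in Theorem \ref{thmFree}, and write $X_0=X_J$. For each $i$ choose $T$-eigenvectors $s_{i0},s_{i1},\dots$ which generate the module $H^0(\cX_J,\cL_i)$. They are the \emph{coordinates} of an equivariant embedding
$$\cX_J\subset\bP\times A_J,\qquad\bP=\prod_{i=1}^\rho\bP^{N_i}.$$
From now on $\om=\sum\alpha_i\om_i$, where $\om_i$ is the Fubini--Study form of the $i$th factor. Let $\mu$ be the moment map of the maximal compact subgroup $T_c\subset T$ on $(\bP,\om)$.

\subsection{The intersection complex}
Every component of $X_0$ has complexity zero, so $X_0$ has finitely many orbits. For an orbit $O$, the map $\mu$ identifies $\bar O/T_c$ with a convex polytope $P_O$, whose faces correspond to the orbits in $\bar O$ \cite{At}. Let $U_O$ be the union of the orbits whose closure contains $O$.

\begin{lemma}\label{lmComplex}
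The $P_O$ have pairwise disjoint relative interiors. They form a polytopal complex $B$, and $\mu$ identifies $X_0/T_c$ with $B$. The same holds with a single $\om_i$ in place of $\om$. Each $U_O$ is the locus in $X_0$ where a monomial in the coordinates is nonzero, and it is affine.
\end{lemma}

\begin{proof}
The polytope $P_O$ is the slice at $m=(\alpha_i)$ of the rational cone spanned by the weights of the coordinates which do not vanish on $O$. Suppose the relative interiors of $P_O$ and $P_{O'}$ meet. Then the relative interiors of the two cones share a lattice point. So there are two monomials of equal weight, involving exactly the coordinates not vanishing on $O$ and on $O'$ respectively. By Theorem \ref{thmFree} they are proportional on $X_0$. Hence the same coordinates vanish on $O$ and on $O'$. Two distinct orbits with this property are separated by a ratio of monomials of equal weight, which Theorem \ref{thmFree} again forbids. So $O=O'$.

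The intersection of two of the polytopes is thus a convex union of faces of each, hence a common face. The same argument applies to a single factor, since $\cL_i$ is very ample. Finally, the product of the coordinates not vanishing on $O$ is nonzero on an orbit $O'$ exactly when $P_O\subset P_{O'}$, that is, when $O'\subset U_O$.
\end{proof}

\begin{lemma}\label{lmWall}
A wall $O$ lies on exactly two components, and
$$U_O\cong(\C^*)^{n-1}\times\{xy=0\},$$
where the coordinates $z=(z_1,\dots,z_{n-1})$, $x$ and $y$ are $T$-eigenfunctions. Number the coordinates of $\bP$ so that no $s_{i0}$ vanishes on $O$. Then each $s_{ia}/s_{i0}$ restricts on $U_O$ to a constant multiple of a monomial $z^\beta x^p$ or $z^\beta y^p$, with $p\geq0$.
\end{lemma}

\begin{proof}
The dualizing sheaf of $X_0$ is generated by the invariant form $\Omega$. The normalization of a component is a toric variety, on which an invariant $n$-form has a simple pole along every boundary divisor. So $X_0$ is singular along $O$. Being semi-log canonical, it has two transverse smooth branches there, and the residues of $\Omega$ on the two branches are opposite.

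The normalization map of a component is a bijection on orbits, since on both sides the orbits correspond to the faces of one polytope. If the two branches lay on one component, the preimage of $O$ would be a single orbit, covering $O$ twice. The covering involution would be a translation, and would preserve the residue. This is impossible. So $O$ lies on two components $Y$ and $Y'$, each smooth along $O$. Each meets $U_O$ in a copy of $(\C^*)^{n-1}\times\C$, and the characters of $O$ extend to eigenfunctions on both. This gives the description of $U_O$.

If $s_{ia}$ vanishes on $Y$ or on $Y'$, the last claim is clear. Otherwise its weight lies in the $\om_i$-polytopes of both components. By Lemma \ref{lmComplex} it lies in the polytope of $O$. So $s_{ia}$ does not vanish on $O$, and $s_{ia}/s_{i0}$ is a multiple of some $z^\beta$.
\end{proof}

\begin{prop}\label{propTopology}
The complex $B$ is a closed orientable pseudomanifold with $b_i(B)=h^{0,i}(V)$. The link of a cell of codimension $c$ has no reduced rational cohomology in degrees below $c-1$. If $n\le3$, then $B$ is a manifold.
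\end{prop}

\begin{proof}
Each $U_O$ is reduced and connected with finitely many orbits, so $\cO(U_O)^T=\C$. Its image $\mu(U_O)$ is the open star of $P_O$, which is contractible. A nonempty intersection of sets $U_O$ is again of this form. Comparing \v Cech complexes gives
$$H^i(U,\cO)^T\cong H^i(\mu(U);\C)$$
for every invariant open $U\subset X_0$. Take $U=U_O\setminus O$, whose image retracts onto the link of $P_O$. Since $X_0$ is Cohen--Macaulay, $H^i_O(U_O,\cO)=0$ for $i<c$. The claim about links follows.

Now take $U=X_0$. Semi-log canonical singularities are Du Bois \cite[Chapter 6]{K2}. So $h^i(X_0,\cO)=h^i(V,\cO)$, and $H^i(X_0;\C)\to H^i(X_0,\cO)$ is onto. The latter shows that $T$ acts trivially on $H^i(X_0,\cO)$. Hence $b_i(B)=h^{0,i}(V)$.

By Lemma \ref{lmWall} each $(n-1)$-cell lies in exactly two $n$-cells. Both $B$ and the links of cells of codimension at least two are connected, so $B$ is a closed pseudomanifold. It is orientable since $b_n(B)=1$. The links in codimension two are circles. Those in codimension three are closed connected orientable surfaces with $b_1=0$, hence spheres.
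\end{proof}

\subsection{Restriction to a curve}
For $c\in\Z_{>0}^r$ consider the base change $t=\tilde t^{\,\sum c_jv_j(t)}$ of $C$. It maps to $A_J$ by $u_j=\tilde t^{\,c_j}$. Let $\cX$ be the pullback of $\cX_J$. It is a model of the base change of $X$, with central fiber $X_0$. It is minimal because $X_0$ is reduced and $\Omega$ generates the relative dualizing sheaf. From now on we write $t$ for $\tilde t$, and $X_t\subset\bP$ for the fibers of $\cX$. An element $\xi$ of the Lie algebra of $T$ gives a vector field $\xi^\#$ on $\bP$.

\begin{lemma}\label{lmThom}
If $c$ avoids finitely many hyperplanes, then for every $\xi$
$$\sup_{x\in X_t}\operatorname{dist}\big(\xi^\#(x),T_xX_t\big)\longrightarrow0\qquad\text{as }t\to0.$$
\end{lemma}

\begin{proof}
Send a point of $C^\circ\times T\subset A_J$ to the projectivized conormal bundle of its fiber. This is an equivariant morphism to the Hilbert scheme of $\bP(T^*\bP)$. Embed the latter equivariantly in a projective space with a basis of eigenvectors. The ratio of two nonzero coordinates of our morphism is a rational $T$-eigenfunction on $C^\circ\times T$. So it is a Laurent monomial $u^a$, with $a\in\Z^r$, times a unit of $\cO_{C,0}$. Choose $c$ such that $\langle c,a\rangle\ne0$ for all nonzero exponents $a$ which occur. Along our curve, the coordinates of lowest order then all have the same $T$-weight. So the limit at $t=0$ of the conormal bundles of the $X_t$ is $T$-invariant.

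By specialization of conormal varieties \cite{Kl}, each irreducible component of the limit is the conormal variety of its image in $\bP$. That image is $T$-invariant, since $T$ is connected. So every covector in the limit annihilates $\xi^\#$. The lemma follows by compactness.
\end{proof}

We fix such a $c$.

\begin{lemma}\label{lmNormalForm}
For a wall $O$, the coordinates $z,x,y$ of Lemma \ref{lmWall} can be chosen and extended to a neighborhood of $U_O$ in $\cX$ so that $xy=t^e$ for some $e\ge1$. The map $(z,x,y,t)$ to $(\C^*)^{n-1}\times\{xy=t^e\}$ is then a local isomorphism at every point of $U_O$.
\end{lemma}

\begin{proof}
By Lemma \ref{lmComplex}, $U_O$ is the central fiber of an affine open subset of $\cX$. Lift $z,x,y$ to regular functions on it, and shrink it so that the $z_i$ are invertible. Then $xy=t^jG$ with $j\ge1$ and $G$ regular. Write $G=g(z)+xa+yb$ modulo $t$, where $g$ is a Laurent polynomial. Replacing $x$ by $x-t^jb$ and $y$ by $y-t^ja$, we obtain
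\begin{equation}\label{eqSlab}
xy=t^j\big(g(z)+tG'\big).
\end{equation}
If $g=0$ we can repeat this with a larger $j$.

Near a point $z_0\in O$, the map $(z,x,y,t)$ is an embedding. By flatness its image is the hypersurface $\Psi=0$, where $\Psi=xy-t^j(g+tG')$ and $G'$ is written as a holomorphic function of $(z,x,y,t)$. The equations $\Psi_x=\Psi_y=0$ determine $x$ and $y$ as functions of $(z,t)$ divisible by $t^{j+1}$. Substituting them in $\Psi$ gives a function
$$\Psi_0(z,t)=-t^j\big(g(z)+O(t)\big).$$
A zero of $\Psi_0$ with $t\ne0$ gives a point of the smooth $n$-fold $X_t$ whose tangent space contains $\partial_x$ and $\partial_y$. At that point $z|_{X_t}$ is not a submersion. But the vectors $\xi^\#(z_0)$ span $T_{z_0}O$. So by Lemma \ref{lmThom}, $z|_{X_t}$ is a submersion near $z_0$ for small $t\neq0$. Hence $\Psi_0$ is $t^e$ times a unit near $(z_0,0)$, for some $e\ge j$.

The number $e$ is the least exponent for which $t^e$ vanishes on the critical subscheme of $t$ near $z_0$. It is therefore independent of our choices, and the repetition stops. When it does, $g\ne0$, so $j=e$ and $g(z_0)\ne0$. This holds at every $z_0\in O$, so $g$ is a monomial. Replace $y$ by $y/(g+tG')$ in \eqref{eqSlab}. The new $y$ is still an eigenfunction on $U_O$, and $xy=t^e$. The last claim holds because a map of flat families which is an isomorphism on central fibers is a local isomorphism along them.
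\end{proof}

\begin{proof}[Proof of Theorem \ref{thmToric}]
The model $\cX$ is minimal, and $\alpha$ extends to the ample class $\sum\alpha_ic_1(\cL_i)$. Property (1) is Lemma \ref{lmComplex}. Property (2) is Lemmas \ref{lmWall} and \ref{lmNormalForm}.
\end{proof}

\subsection{Continuity of parallel transport}
We restrict $\cX$ to a small closed disk $\bD=\{|t|\le t_0\}$ and measure lengths in the product metric of $\bP\times\bD$. Let $\Sigma\subset X_0$ be the union of the orbits of dimension at most $n-2$, so that $\mu(\Sigma)=\Delta$. We first make $\om$ torus invariant near the walls.

Near a wall $O$ we have $\om=dd^c\psi_O$, where, with $d^c$ suitably normalized,
$$\psi_O=\sum_i\alpha_i\log\sum_a|s_{ia}/s_{i0}|^2.$$
By Lemma \ref{lmWall}, on $\cX$ we can write $s_{ia}/s_{i0}=M_{ia}+t\,h_{ia}$. Here $M_{ia}$ is a constant times a monomial in the coordinates of Lemma \ref{lmNormalForm}, $h_{ia}$ is holomorphic, and $M_{i0}=1$. Put
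$$\psi_O'=\sum_i\alpha_i\log\sum_a|M_{ia}|^2.$$
This function is invariant under the compact $n$-torus which rotates the $z_i$ and acts by $(x,y)\mapsto(e^{i\vartheta}x,e^{-i\vartheta}y)$. That action preserves $t$. By Taylor's formula $\psi_O'-\psi_O=\operatorname{Re}(tk_O)$, where $k_O$ is locally the restriction of a smooth function on $\bP\times\bD$.

The walls are disjoint closed subsets of $(\bP\times\bD)\setminus\Sigma$. So there is a smooth function $k$ on this manifold which agrees with $k_O$ on $\cX$ near each wall $O$. We have no control of $k$ near $\Sigma$, and we compensate by cutting it off in $t$. Let $\{\beta_j\}_{j\ge1}$ be a locally finite partition of unity on $(\bP\times\bD)\setminus\Sigma$ with compact supports. Let $\sigma:[0,\infty)\to[0,1]$ be smooth, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. For numbers $0<t_j<t_0$ to be chosen, put
$$\phi_j=\sigma(|t|/t_j)\operatorname{Re}(t\beta_jk),\qquad\phi=\sum_j\phi_j,\qquad\om'=\om+dd^c\phi.$$
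Near each point of $X_0\setminus\Sigma$ we have $\phi=\operatorname{Re}(tk)$. Hence
\begin{equation}\label{eqInvariant}
\om'=\om\ \text{ on }X_0\setminus\Sigma,\qquad\om'=dd^c\psi'_O\ \text{ on $\cX$ near each wall }O.
\end{equation}

The function $t\,\sigma(|t|/t_j)$ is bounded by $|t|$, and its first derivatives are bounded independently of $t_j$. So there are constants $C_j$, independent of $t_j$, such that $|\phi_j|\le C_j|t|$ and
$$|dd^c\phi_j(\zeta,v)|\le C_j\big(|t||\zeta|+|dt(\zeta)|\big)|v|$$
for all tangent vectors $\zeta,v$ with $dt(v)=0$. Choose the $t_j$ so that $\sum C_jt_j\le1/2$. For real $t>0$ put $\gamma(t)=\sum_{t_j\ge t}C_j$. This function is nonincreasing and its integral is at most $1/2$. So $t\gamma(t)\le1/2$, and $t\gamma(t)\to0$ as $t\to0$. Over $t$ we have
\begin{equation}\label{eqBounds}
|\phi|\le t\gamma(t),\qquad|dd^c\phi(\zeta,v)|\le\gamma(t)\big(t|\zeta|+|dt(\zeta)|\big)|v|.
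\end{equation}
In particular $\om'$ is a K\"ahler form on each $X_t$ with $t>0$. It equals $\om$ on $X_{t_0}$, and $(\om'-\om)|_{X_t}\to0$ uniformly as $t\to0$. Let
$$\Phi_t:(X_{t_0},\om)\to(X_t,\om'),\qquad0<t\le t_0,$$
be symplectic parallel transport for $\om'$ along the real axis. Write $X_0^\circ$ for the union of the $n$-dimensional orbits.

\begin{lemma}\label{lmTransport}
As $t\to0$ the maps $\Phi_t$ converge uniformly to a continuous surjection $\Phi:X_{t_0}\to X_0$. It restricts to a symplectomorphism $\Phi^{-1}(X_0^\circ)\to X_0^\circ$, and $\Phi^{-1}(X_0^\circ)$ has full measure.
\end{lemma}

\begin{proof}
On $\cX\setminus X_0$ there is a \L ojasiewicz inequality $|dt|\ge C^{-1}|t|^\nu$ with $\nu<1$. To see this, pass to a resolution on which $t$ is locally a monomial. The inequality is elementary for a smooth metric on the resolution. The pulled back metric is bounded above by such a metric, so it gives $dt$ a larger norm.

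Let $\zeta_0$ be the shortest vector tangent to $\cX$ with $dt(\zeta_0)=1$. Then $|\zeta_0|\le Ct^{-\nu}$, and $\zeta_0$ is $\om$-orthogonal to the fiber. The $\om'$-horizontal lift of $\partial_t$ is $\zeta=\zeta_0+v$ with $v$ tangent to the fiber. From $\om'(\zeta,iv)=0$ and \eqref{eqBounds} we get
$$\tfrac12|v|^2\le\om'(v,iv)=-dd^c\phi(\zeta_0,iv)\le\big(\tfrac12|\zeta_0|+\gamma(t)\big)|v|.$$
Thus $|\zeta|\le2Ct^{-\nu}+2\gamma(t)$. This bound is integrable on $(0,t_0]$, which proves uniform convergence.

Near $X_0^\circ$ the function $t$ is a submersion, and $\om'$ is smooth and fiberwise nondegenerate. So $\zeta$ extends smoothly over $X_0^\circ$. By existence and uniqueness of trajectories, and by \eqref{eqInvariant}, $\Phi$ is a symplectomorphism over $X_0^\circ$. Its image is compact and dense, so it is onto. Since $\cX$ is flat and $X_0$ is reduced, $X_0^\circ$ and $X_{t_0}$ have the same volume. This gives the last claim.
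\end{proof}

\subsection{Smoothness across the walls}
Define
$$f=\mu\circ\Phi:X_{t_0}\to B.$$
Over the interior of an $n$-cell, Lemma \ref{lmTransport} identifies $f$ with the moment map of an open orbit. So there $f$ is a Lagrangian torus bundle, and the cell carries the integral affine structure of a moment polytope.

\begin{lemma}\label{lmSmooth}
These integral affine structures extend to one on $B\setminus\Delta$. Over $B\setminus\Delta$ the map $f$ is a smooth Lagrangian torus bundle, and it induces this structure.
\end{lemma}

\begin{proof}
Fix a wall $O$. Let $\zeta_1,\dots,\zeta_n$ generate the torus action which preserves $\psi'_O$, with $\zeta_n$ rotating $x$ and $y$. Put
$$\mu_O=\big(d^c\psi'_O(\zeta_1),\dots,d^c\psi_O'(\zeta_n)\big).$$
Up to sign, this is a moment map for $dd^c\psi_O'$. On each of the two branches of $U_O$, both $\mu_O$ and $\mu$ are moment maps for $\om$ and the compact torus of that branch. So $\mu_O=\ell\circ\mu$ on $U_O$, where $\ell$ is continuous and is an integral affine chart on each of the two $n$-cells. The last component of $\mu_O$ vanishes on $O$. It has opposite signs on the two branches, because $x$ and $y$ have opposite weights. Hence $\ell$ is a homeomorphism from $\mu(U_O)$ onto an open subset of $\R^n$. These maps $\ell$ define the integral affine structure.

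Let $x_0\in\Phi^{-1}(O)$. By uniform convergence there are a neighborhood $N$ of $x_0$ and $t_*>0$ such that, for $t\le t_*$, the set $\Phi_t(N)$ lies in a region where $\om'=dd^c\psi'_O$ and $(z,x,y,t)$ is a local isomorphism. The $\zeta_i$ are tangent to the fibers, so they are $\om'$-orthogonal to the horizontal lift. Therefore $\mu_O$ is constant along these trajectories, and on $N$ we have
$$\ell\circ f=\mu_O\circ\Phi=\mu_O\circ\Phi_{t_*}.$$
The torus acts freely where $t\ne0$. So the right side is a smooth submersion with Lagrangian fibers.

Thus $f$ is a proper Lagrangian submersion over $B\setminus\Delta$, hence a fiber bundle. Its fibers are tori, since they are tori over the open $n$-cells.
\end{proof}

\subsection{Proof of Theorem \ref{thmMain}}

\begin{proof}[Proof of Theorem \ref{thmMain}]
As noted at the start of Section 2, we may take $(V,\om)=(X_{t_0},\om)$. By Lemmas \ref{lmTransport} and \ref{lmSmooth}, $f$ is a continuous surjection, it is a Lagrangian torus bundle over $B\setminus\Delta$, and $f^{-1}(\Delta)$ has measure zero. Property (3) is Proposition \ref{propTopology}. Four points remain.

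\medskip\noindent\textit{The Maslov class.}
For $b$ in an open $n$-cell, the tori $\Phi_t(f^{-1}(b))$ form a smooth family of Lagrangians up to $t=0$. At $t=0$ the torus is a $T_c$-orbit, on which the invariant form $\Omega$ has constant phase. So its Maslov class is zero for all $t$. By continuity the same holds for all $b\in B\setminus\Delta$.

\medskip\noindent\textit{Involutivity.}
The map $f$ is the uniform limit of the smooth maps $\mu\circ\Phi_t$. Let $\xi,\xi'$ lie in the Lie algebra of $T_c$. The $\om$-Hamiltonian vector field of $\langle\mu,\xi\rangle|_{X_t}$ is the orthogonal projection of $\xi^\#$ to $TX_t$. By Lemma \ref{lmThom} it is $\xi^\#+o(1)$, uniformly on $X_t$. We also have $\om'=\om+o(1)$ on $X_t$. So the Poisson bracket of $\langle\mu,\xi\rangle$ and $\langle\mu,\xi'\rangle$ on $(X_t,\om')$ is
$$\om(\xi^\#,\xi'^\#)+o(1)=o(1).$$
As $\Phi_t$ is a symplectomorphism, $f$ is involutive.

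\medskip\noindent\textit{Connected fibers.}
Let $b$ lie in the relative interior of $P_O$. The variety $U_O$ is connected and Cohen--Macaulay, so $U_O\setminus\Sigma$ is connected. Hence the open star of $b$ stays connected after removing $\Delta$. So do its dilates $N_\epsilon$ about $b$ by factors $\epsilon<1$. The sets $f^{-1}(N_\epsilon\setminus\Delta)$ are then connected, and they are dense in $f^{-1}(N_\epsilon)$. The fiber $f^{-1}(b)$ is the decreasing intersection of their closures, so it is connected.

\medskip\noindent\textit{Stein neighborhoods.}
Put $q_{ia}=|s_{ia}|^2/\sum_{a'}|s_{ia'}|^2$. The moment map $\mu$ is a linear function of the $q_{ia}$. For $b\in B$, let $\lambda_{ia}$ be the value of $q_{ia}$ on the $T_c$-orbit $\mu^{-1}(b)\cap X_0$. Define a continuous function $\psi_b:\bP\to[0,\infty]$ by
$$\psi_b=\sum_i\alpha_i\sum_{a:\ \lambda_{ia}>0}\lambda_{ia}\log\frac{\lambda_{ia}}{q_{ia}}.$$
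Where it is finite it is smooth, and $dd^c\psi_b=\om$. By strict concavity of the logarithm it vanishes exactly where all $q_{ia}=\lambda_{ia}$. So the zero set of $\psi_b\circ\Phi$ is $f^{-1}(b)$, and the compact sets $K_\epsilon=\{\psi_b\circ\Phi\le\epsilon\}$ form a neighborhood basis of this fiber.

Fix $\epsilon>0$. For small $t$ choose a regular value $\epsilon'\in(2\epsilon,3\epsilon)$ of $\psi=(\psi_b+\phi)\circ\Phi_t$. By \eqref{eqBounds} and Lemma \ref{lmTransport}, if $t$ is small enough then
$$K_\epsilon\subset\{\psi\le\epsilon'\}\subset K_{4\epsilon}.$$
The function $\psi$ is a K\"ahler potential for $\om$ with respect to the complex structure pulled back by $\Phi_t$. So $\{\psi\le\epsilon'\}$ is the required Stein domain.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corMain}]
If $h^{2,0}(V)=0$, every K\"ahler class on $V$ is a positive combination of classes of ample line bundles. The monodromy on $H^2$ is finite, since it preserves a polarization and a definite form on its primitive part. After a finite base change, multiples of these ample classes therefore come from line bundles on $X$. These bundles are ample over a Zariski open subset of the base containing the point under $V$. We discard the other fibers. Maximality is preserved by base change, so Theorem \ref{thmMain} applies.

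A simply connected Calabi--Yau threefold has $h^{2,0}=h^{1,0}=0$. By Proposition \ref{propTopology}, $B$ is then a closed $3$-manifold. Since $f$ is a quotient map with connected fibers, it is onto on fundamental groups. So $B$ is simply connected, and $B\cong S^3$ by Perelman's theorem.
\end{proof}

\end{document}
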